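\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ran}{ran}
\def\phi{\varphi}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Invariant cones, Morse index and generic blow-up for the supercritical harmonic map flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
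\maketitle

\begin{abstract}
We study the singularities that generic initial data produce in the harmonic map heat flow
\[
\partial_t u=\Delta u+\Gamma(u)(\nabla u,\nabla u),\qquad u:M^n\times[0,T)\to N,
\]
between closed manifolds, with $n\ge 3$ and without symmetry. We prove that, for a residual set of smooth initial maps, an asymptotically self-similar singularity of Type I occurs at only one point and has a linearly stable profile. This holds in every dimension and for every target, and it includes cylindrical profiles. For $n=3$ and analytic $N$ we show that every Type I singularity is asymptotically self-similar, so the result covers all Type I singularities. In particular a generic flow from a three-manifold into $S^K$, $K\ge6$, does not form a Type I singularity. No comparison principle between solutions is available. The proof uses instead an invariant cone of variations, together with the fact that every profile has $n+1$ negative eigenvalues with sum $-(n+2)$, where $n+2$ is the parabolic dimension of space-time. Type II singularities are not treated.
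\end{abstract}

\section{Introduction}

This paper concerns the first singular time of the problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
\partial_t u=\Delta u+\Gamma(u)(\nabla u,\nabla u), & \mbox{ in } M\times(0,T),\\
u(\cdot,0)=u_0, & \mbox{ on } M.
\end{array}\right.
\end{equation}
Here $M$ is a closed Riemannian manifold of dimension $n\ge3$, $N$ is a closed smooth submanifold of $\R^d$, $-\Gamma$ is its second fundamental form, and $u_0\in C^\infty(M,N)$. In these dimensions the problem is energy supercritical, and smooth solutions can blow up in a self-similar way. One expects that an unstable self-similar singularity disappears under a generic perturbation of $u_0$. This is the counterpart for (\ref{eq}) of Huisken's conjecture on mean curvature flow. We prove it for singularities of Type I.

\subsection{Main results and assumptions on the blow-up}

\noindent\textbf{Type I blow-up.} Let $[0,T)$ be the maximal interval on which $u$ is smooth. The solution \emph{blows up with Type I} if $T<\infty$ and, for some $A\ge1$,
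\begin{equation}\label{typeI}
|\nabla u(\cdot,t)|\le \frac{A}{\sqrt{2(T-t)}},\qquad 0\le t<T.
\end{equation}
A point $x$ is a \emph{blow-up point} if $\nabla u$ is unbounded in every neighbourhood of $(x,T)$.

\medskip
\noindent\textbf{Profiles.} Put $\cL=-\Delta+y\cdot\nabla$ on $\R^n$. A \emph{profile} is a smooth map $\phi:\R^n\to N$ with bounded gradient such that
\begin{equation}\label{profile}
\cT(\phi):=-\cL\phi+\Gamma(\phi)(\nabla\phi,\nabla\phi)=0 .
\end{equation}
Equivalently, $\phi(y/\sqrt{-2t})$ solves the flow for $t<0$. Identify $T_xM$ with $\R^n$ by an orthonormal frame, and let $\omega(x)$ be the set of locally uniform limits of
\[
y\mapsto u\big(\exp_x(ry),\,T-r^2/2\big)
\]
along sequences $r\to0$. If (\ref{typeI}) holds and $x$ is a blow-up point, then $\omega(x)$ is a nonempty compact set of nonconstant profiles; see Section \ref{prelim}.

\medskip
\noindent\textbf{Morse index.} Let $\gamma$ be the standard Gaussian measure on $\R^n$. Profiles are critical points of
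\[
F(\phi)=\frac12\int_{\R^n}|\nabla\phi|^2\,d\gamma ,
\]
and $\ind\phi$ denotes their Morse index. A nonconstant profile always has $\ind\phi\ge n+1$ (Lemma \ref{modes}). The corresponding directions only move the singularity in space and time.

\begin{definition}
A nonconstant profile is \emph{stable} if $\ind\phi=n+1$. A blow-up point $x$ has \emph{constant index} if all elements of $\omega(x)$ have the same index. It is \emph{asymptotically self-similar} if all elements of $\omega(x)$ agree up to rotations of $\R^n$ and isometries of $N$.
\end{definition}

Asymptotically self-similar points have constant index. Our main result is the following.

\begin{theorem}\label{main}
There is a residual set $\mathcal G\subset C^\infty(M,N)$ with the following property. If $u_0\in\mathcal G$ and the solution of (\ref{eq}) blows up with Type I, then at most one blow-up point has constant index, and all profiles at such a point are stable.
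\end{theorem}

The condition on the index is often automatic. Write $\jb y=(1+|y|^2)^{1/2}$, and call a profile \emph{conical} if $|\nabla\phi|\le C\jb y^{-1}$.

\begin{theorem}\label{unique}
Let $N$ be real analytic and let $u$ blow up with Type I. If $\omega(x)$ contains a conical profile $\phi$, then $\omega(x)=\{\phi\}$. If $n=3$, every profile is conical.
\end{theorem}

\begin{corollary}\label{three}
Let $n=3$, let $N$ be real analytic and let $u_0\in\mathcal G$. If the solution blows up with Type I, then it has exactly one blow-up point, and the profile there is unique and stable.
\end{corollary}

For round spheres of large dimension there are no stable profiles.

\begin{corollary}\label{spheres}
Let $N=S^K$ with $K\ge n+3$ and let $u_0\in\mathcal G$. If the solution blows up with Type I, then no blow-up point is asymptotically self-similar. If $n=3$, the solution does not blow up with Type I.
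\end{corollary}

\begin{example}
For $3\le n\le 6$ there are infinitely many corotational profiles $\R^n\to S^n$ \cite{Fan}. As maps into $S^{n+1}$ they are all unstable, by Lemma \ref{sphereindex}. Hence a generic flow into $S^{n+1}$ has no asymptotically self-similar Type I singularity modelled on any of them.
\end{example}

\begin{remark}
Two cases of the genericity problem are left open. The first is blow-up that violates (\ref{typeI}). The second, which can occur only if $n\ge4$ or $N$ is not analytic, is a Type I point whose rescalings oscillate forever between profiles of different indices.
\end{remark}

\subsection{Outline of the method}

Suppose that all data in an open set form a singularity of index $J>n+1$. We choose a $J$-dimensional disc of such data whose variations, shortly before the singular time, lie in a cone around the negative eigenspace. The flow preserves this cone. Consequently the data which blow up in a given parabolic cube of size $r$ have measure at most about $r^{\sigma}$, where $-\sigma$ is the sum of the negative eigenvalues.

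There are about $r^{-n-2}$ such cubes, so we need $\sigma>n+2$. The $n+1$ negative eigenvalues which every profile has contribute exactly $n+2$, also when the profile is cylindrical. One further negative eigenvalue therefore forces the disc to have measure zero. The argument does not need to know how the blow-up point depends on the data.

\subsection{Background on generic singularities}

The flow was introduced in \cite{ES}. Its self-similar blow-up limits were studied in \cite{Struwe,GH,LW}. Numerical work \cite{BB} indicates that for $3\le n\le6$ generic corotational blow-up into $S^n$ follows a single profile. For $n=3$ nonlinear stability of self-similar blow-up under corotational perturbations was proved in \cite{BDS}. The linear stability theory of general profiles was developed by Zhang \cite{Zhang}, following Colding and Minicozzi \cite{CM}. We know of no earlier result for (\ref{eq}) with $n\ge3$ that excludes unstable profiles for generic initial maps without symmetry.

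Much more is known for mean curvature flow of hypersurfaces, where one can perturb to one side; see \cite{CCMS,SX,DHS}. Invariant cones are used in this setting in \cite{SX}. The closest result for harmonic maps is the recent work of Li \cite{Li} on the elliptic problem. It shows, under suitable hypotheses, that for generic boundary data the links of isolated singularities have the smallest possible Morse index.

Several of our tools are adapted from elsewhere. Bounding a measure by an unstable Jacobian is the idea of the volume lemma of Bowen and Ruelle \cite{BR}. Covering the possible locations of singularities in a family of solutions is familiar from \cite{FRS}. Theorem \ref{unique} is an analogue of a theorem of Chodosh and Schulze \cite{CS}, and its proof follows the method of Simon \cite{Simon}. The test fields in Lemma \ref{sphereindex} are those of Leung \cite{Leung}.

\section{Linear problems in Gaussian space}

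Extend $\Gamma$ to a smooth compactly supported function on $\R^d$ whose values are symmetric bilinear maps. Let $P(p)$ be the orthogonal projection onto $T_pN$, and let $\pi$ be the nearest point projection onto $N$.

Let $H=L^2(\gamma;\R^d)$, with norm $\|\cdot\|$. Let $H^1$ be the corresponding Sobolev space and $H^{-1}$ its dual. Recall that $\||y|f\|\le C\|f\|_{H^1}$. Hence $H^1\subset H$ is compact and $\partial_i:H\to H^{-1}$ is bounded. We write $\cP_A$ for the set of profiles with $|\nabla\phi|\le A$. By elliptic estimates it is compact in $C^\infty_{loc}$.

A field $\xi$ is \emph{tangent} if $P(\phi)\xi=\xi$. Linearizing (\ref{profile}) gives the Jacobi operator on tangent fields,
\begin{gather*}
\cJ_\phi\xi=\cL\xi-B_\phi\nabla\xi-C_\phi\xi,\\
B_\phi\nabla\xi=2\Gamma(\phi)(\nabla\phi,\nabla\xi),\qquad
C_\phi\xi=D\Gamma(\phi)[\xi](\nabla\phi,\nabla\phi).
\end{gather*}
It is the self-adjoint operator of the second variation $Q_\phi$ of $F$, and it has compact resolvent. Let $\mu_1\le\mu_2\le\cdots$ be its eigenvalues and put
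\[
\sigma(\phi)=\sum_{\mu_i<0}|\mu_i|,\qquad S_\phi=e^{-\cJ_\phi}P(\phi):H\to H .
\]
The operator $S_\phi$ is compact and self-adjoint. Let $\Pi_\phi$ be the orthogonal projection of $H$ onto the span of the eigenfields with $\mu_i<0$.

\begin{lemma}\label{modes}
If $\phi$ is a nonconstant profile, then $-2$ is an eigenvalue of $\cJ_\phi$, and $-1$ is an eigenvalue of multiplicity at least $n$.
\end{lemma}

\begin{proof}
Differentiate (\ref{profile}) along translations and dilations. With $Z=y\cdot\nabla\phi$ we get
\[
\cJ_\phi(a\cdot\nabla\phi)=-a\cdot\nabla\phi,\qquad \cJ_\phi Z=-2Z .
\]
We have $Z\not\equiv0$, since a continuous map that is constant along rays is constant. Let $E=\{b\in\R^n: b\cdot\nabla\phi\equiv0\}$. For $b\in E$ we have $b\cdot\nabla Z=0$ and $\cL(b\cdot y)=b\cdot y$, so
\[
\cJ_\phi\big((b\cdot y)Z\big)=-(b\cdot y)Z .
\]
These fields have polynomial growth, and so belong to $H^1$ by the Caccioppoli inequality.

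Suppose that $a\cdot\nabla\phi+(b\cdot y)Z=0$ with $a\in E^\perp$ and $b\in E$. Differentiating in the direction $b$ gives $b=0$, and then $a=0$. So the multiplicity of $-1$ is at least $n$.
\end{proof}

\begin{lemma}\label{sphereindex}
If $\phi:\R^n\to S^K$ is a stable profile, then its image spans $\R^{K+1}$ and $K\le n+2$.
\end{lemma}

\begin{proof}
Here $\cL\phi=|\nabla\phi|^2\phi$ and $Q_\phi(\xi)=\int(|\nabla\xi|^2-|\nabla\phi|^2|\xi|^2)\,d\gamma$. Suppose that a unit vector $a$ is orthogonal to the image. Then $|Z|a$ is tangent and $Q_\phi(|Z|a)\le Q_\phi(Z)<0$. This field is $Q_\phi$-orthogonal to those of Lemma \ref{modes}, which take values in $a^\perp$. So $\ind\phi\ge n+2$, a contradiction.

Now put $m(a)=\|\nabla(a\cdot\phi)\|^2$. This quadratic form has trace $2F(\phi)$. It is positive definite, because a constant component of $\phi$ vanishes by the equation. The equation also gives $m(a)=\int|\nabla\phi|^2(a\cdot\phi)^2d\gamma$, and hence
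\[
Q_\phi\big(a-(a\cdot\phi)\phi\big)=3m(a)-2F(\phi)|a|^2 .
\]
If $K\ge3$, at most two eigenvalues of $m$ are as large as one third of its trace. Thus $K-1\le\ind\phi=n+1$.
\end{proof}

The next lemma shows that local convergence of bounded coefficients is enough to control the linear evolution in norm.

\begin{lemma}\label{compact}
Let $\phi$ be a profile, and let $W_i\in L^2(0,1;H^1)\cap C([0,1];H)$ solve
\[
\partial_sW_i+\cL W_i=B_i\nabla W_i+C_iW_i+f_i,\qquad \|W_i(0)\|\le1 .
\]
Assume that
\begin{enumerate}
\item $B_i,C_i$ are uniformly bounded and converge locally uniformly to $B_\phi,C_\phi$;
\item $\|f_i(s)\|_{H^{-1}}\le\eps_i(1+\|W_i(s)\|_{H^1})$ with $\eps_i\to0$;
\item $|W_i-P(\phi)W_i|\le o(1)|W_i|$ on compact sets.
\end{enumerate}
Then $\|W_i(1)-S_\phi W_i(0)\|\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Testing with $W_i$ gives, for large $i$,
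\begin{equation}\label{energy}
\frac{d}{ds}\|W_i\|^2+\|\nabla W_i\|^2\le C\|W_i\|^2+C\eps_i .
\end{equation}
So $W_i$ is bounded in $L^\infty H\cap L^2H^1$, and $\partial_sW_i$ is bounded in $L^2H^{-1}$. By the Aubin--Lions lemma we may assume that $W_i(s)\to W(s)$ weakly in $H$ for all $s$, and strongly for almost all $s$. The limit is continuous in $H$, is tangent, and solves $\partial_sW=-\cJ_\phi W$. Thus $W(1)=S_\phi W(0)$.

By (\ref{energy}), $\limsup\|W_i(1)\|^2\le e^{C(1-s)}\|W(s)\|^2$ for almost all $s$. Letting $s\to1$ shows that $W_i(1)\to W(1)$ strongly. Finally $S_\phi W_i(0)\to S_\phi W(0)$, since $S_\phi$ is compact.
\end{proof}

\begin{lemma}\label{cont}
The map $\phi\mapsto S_\phi$ is norm continuous on $\cP_A$. For $J\ge1$ and $\beta>0$ the set
\[
\Sigma(A,J,\beta)=\{\phi\in\cP_A:\ \mu_J\le-\beta,\ \mu_{J+1}\ge0\}
\]
is compact, and $\phi\mapsto\Pi_\phi$ is norm continuous on it.
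\end{lemma}

\begin{proof}
Let $\phi_i\to\phi$ and $\|g_i\|\le1$. Lemma \ref{compact}, applied to $e^{-s\cJ_{\phi_i}}P(\phi_i)g_i$, gives $S_{\phi_i}g_i-S_\phi P(\phi_i)g_i\to0$. Also $(P(\phi_i)-P(\phi))g_i\to0$ weakly, and $S_\phi$ is compact. This proves the first claim.

The numbers $e^{-\mu_j}$ are the positive eigenvalues of $S_\phi$ in decreasing order, so they are continuous in $\phi$. On $\Sigma(A,J,\beta)$ we have $\Pi_\phi=h(S_\phi)$ for any continuous $h$ equal to $0$ on $[0,1]$ and to $1$ on $[e^\beta,\infty)$.
\end{proof}

\section{Preliminaries from parabolic theory}\label{prelim}

We use the following standard facts. The solution of (\ref{eq}) depends smoothly on $u_0$ on compact subintervals of $[0,T)$, and it continues as long as its gradient is bounded. If (\ref{typeI}) holds up to the time $T-r^2/2$, where $r\le\min(1,\sqrt T)$, then interior estimates give at that time
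\begin{equation}\label{higher}
|\nabla^ju|\le C_jr^{-j},\qquad|\partial_tu|\le Cr^{-2},
\end{equation}
with constants depending only on $M,N,A$. Finally, under (\ref{typeI}), a point $x$ for which $\omega(x)$ contains a constant map is not a blow-up point. This is the $\eps$-regularity theorem of \cite{Struwe}; see also \cite{GH}.

We record Struwe's monotonicity formula in the form that we need. Let $\vartheta:\R^n\to\R^n$ be smooth, compactly supported and equal to the identity near $0$. For a solution satisfying (\ref{typeI}) put
\begin{equation}\label{V}
V(y,s)=u\big(\exp_x\vartheta(e^{-s}y),\,T-e^{-2s}/2\big).
\end{equation}

\begin{lemma}\label{mono}
For large $s$ the maps $V(s)$ are bounded in every $C^j(\R^n)$, and
\begin{equation}\label{monoeq}
\|\partial_sV-\cT(V)\|\le Ce^{-s},\qquad
\frac{d}{ds}\big(F(V)+Ce^{-2s}\big)\le-\frac12\big(\|\cT(V)\|^2+e^{-2s}\big).
\end{equation}
Every sequence $s_i\to\infty$ has a subsequence along which $V(y,s_i+s)$ converges locally uniformly in $(y,s)$ to a profile $\phi(y)$ in $\cP_A$.
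\end{lemma}

\begin{proof}
The bounds follow from (\ref{higher}). With $r=e^{-s}$ we have
\[
\partial_sV-\cT(V)=r^2\partial_tu-\Delta V-\Gamma(V)(\nabla V,\nabla V).
\]
This is bounded everywhere, and by (\ref{eq}) it is $O(r\jb y)$ where $r|y|$ is small. So it is $O(r\jb y)$ everywhere, which gives the first inequality. The second follows from $\frac d{ds}F(V)=-\ip{\cT(V)}{\partial_sV}$. Hence $\|\cT(V)\|^2+\|\partial_sV\|^2$ is integrable in $s$, and the limits are independent of $s$ and solve (\ref{profile}).
\end{proof}

Let $u,v$ be solutions of the flow. We call $w$ a \emph{variation of $(u,v)$} if either $w=u-v$, or $u=v$ and $w$ is a smooth solution of the linearized flow with $P(u)w=w$. In both cases
\begin{equation}\label{var}
\partial_tw=\Delta w+\Gamma(u)(\nabla u+\nabla v,\nabla w)+\Gamma'[w](\nabla v,\nabla v),
\end{equation}
where $\Gamma'=\int_0^1D\Gamma(v+\theta(u-v))\,d\theta$, and
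\begin{equation}\label{tang}
|w-P(u)w|\le C|u-v||w| .
\end{equation}
Suppose that $u$ and $v$ satisfy (\ref{typeI}) with $2A$ in place of $A$, up to some time. Then $(\partial_t-\Delta)|w|^2\le q(T-t)^{-1}|w|^2$ with $q=q(N,A)\ge1$. By the maximum principle, up to that time,
\begin{equation}\label{sup}
[w]_r:=r^q\sup_M|w(\cdot,T-r^2/2)|\quad\mbox{ does not increase as $r$ decreases.}
\end{equation}

\begin{lemma}\label{dense}
Let $u$ be smooth on $[0,\bar t\,]$. The values at time $\bar t$ of the smooth tangent solutions of the linearized flow on $[0,\bar t\,]$ are uniformly dense among the smooth sections of $u(\bar t)^*TN$.
\end{lemma}

\begin{proof}
Let $\mathcal U(t,t')$ be the linear propagator from time $t'$ to time $t$, and let $0<t'<\bar t$. If $\zeta\in L^2$ is orthogonal to the range of $\mathcal U(t',0)$, then the solution of the adjoint system with value $\zeta$ at $t'$ vanishes at time $0$. The backward uniqueness theorem \cite{LM} states that a solution of such a linear parabolic system, with smooth coefficients, which vanishes at its final time is zero. So $\zeta=0$, and the range is dense in $L^2$.

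Now $\mathcal U(\bar t,t'):L^2\to C^0$ is bounded. Moreover, for a smooth section $\zeta$ of $u(\bar t)^*TN$, we have $\mathcal U(\bar t,t')P(u(t'))\zeta\to\zeta$ uniformly as $t'\to\bar t$. The lemma follows.
\end{proof}

The following two results are used only for Theorem \ref{unique}. They are proved in the Appendix.

\begin{lemma}\label{conical}
If $n=3$, every profile is conical.
\end{lemma}

\begin{proposition}\label{loj}
Let $N$ be real analytic, let $\phi$ be a conical profile and let $\Lambda>0$. There are $\eps,C>0$ and $\theta\in(0,\frac12]$ such that
\[
|F(V)-F(\phi)|^{1-\theta}\le C\|\cT(V)\|
\]
for all $V:\R^n\to N$ with $\|V\|_{C^2}\le\Lambda$ and $\|V-\phi\|\le\eps$.
\end{proposition}

\section{Genericity results}

We treat two situations together: $k=1$ point of index $J_1\ge n+2$, and $k=2$ points of indices $J_1,J_2\ge n+1$. Fix one of them, fix $A\ge1$ and $\beta\in(0,1]$, and put
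\[
\Sigma=\prod_{i=1}^k\Sigma(A,J_i,\beta),\qquad J=\sum_{i=1}^kJ_i .
\]
For $\phi\in\Sigma$ the operators $S_\phi$ and $\Pi_\phi$ act componentwise on $H^k$, and $\sigma(\phi)$ is the sum over the components. In both situations Lemma \ref{modes} gives
\begin{equation}\label{sigma}
\sigma(\phi)\ge kn+2+\beta\qquad\mbox{ for all }\phi\in\Sigma .
\end{equation}

A \emph{centre} is a pair $z=(x,T)$ with $x\in M^k$ and $T>0$. Formulas involving $\exp_x$ are read componentwise, with an orthonormal frame chosen at each $x_i$. Fix a smooth cut-off $\chi$ equal to $1$ on the unit ball and supported in the ball of radius $2$. For small $r$ put
\[
\cR_rw(y)=\chi(\sqrt r\,y)\,w\big(\exp_x(ry),\,T-r^2/2\big),\qquad \cR_rw\in H^k .
\]

\begin{definition}
A solution $u$ is \emph{$\eps$-close to $\phi\in\Sigma$ at $(z,r)$} if it is smooth and satisfies (\ref{typeI}) with constant $2A$ for $0\le t\le T-(r/e)^2/2$, and
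\[
\big|u(\exp_x(\rho y),T-\rho^2/2)-\phi(y)\big|\le\eps\quad\mbox{ for }|y|\le1/\eps,\quad r/e\le\rho\le r .
\]
The cone $\cK(z,r,\phi)$ consists of all $w$ such that
\[
\|(1-\Pi_\phi)\cR_rw\|\le\|\Pi_\phi\cR_rw\|\qquad\mbox{ and }\qquad[w]_r\le\|\Pi_\phi\cR_rw\| .
\]
\end{definition}

Since $\Sigma$ is invariant under rotations, closeness to some element of $\Sigma$ does not depend on the frames.

\begin{lemma}\label{step}
For every $\eta'>0$ there is $\eps>0$ with the following property. If $r\le\min(\eps,\sqrt T)$, if $u$ and $v$ are both $\eps$-close to $\phi\in\Sigma$ at $(z,r)$, and if $w$ is a variation of $(u,v)$, then
\[
\|\cR_{r/e}w-S_\phi\cR_rw\|\le\eta'\big(\|\cR_rw\|+[w]_r\big).
\]
\end{lemma}

\begin{proof}
Otherwise there are counterexamples with $\eps\to0$. We may assume that their profiles converge to some $\phi$, and that $\|\cR_rw\|+[w]_r=1$ after multiplying $w$ by a constant. For $0\le s\le1$ put $\rho=re^{-s}$ and $W(s)=\cR_\rho w$.

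By (\ref{var}), each component of $W$ solves an equation of the form in Lemma \ref{compact}. Its coefficients $B$ and $C$ are bounded by the gradient bounds. They converge locally to $B_\phi$ and $C_\phi$, since by (\ref{higher}) the rescalings of $u$ and $v$ converge to $\phi$ in $C^1_{loc}$.

The remainder $f$ has two parts. On the support of $W$ the rescaled metric is within $O(\rho)$ of the Euclidean one in $C^1$. This contributes $O(\rho)\|W\|_{H^1}$ in $H^{-1}$. The cut-off contributes terms $f^0+\partial_jf^j$ supported in $\{|y|\ge\rho^{-1/2}\}$, with
\[
|f^0|+|f^j|\le C\sup|w|\le Cr^{-q}
\]
by (\ref{sup}). Their norm in $H^{-1}$ is at most $Cr^{-q}e^{-1/(8r)}$.

The third hypothesis of Lemma \ref{compact} follows from (\ref{tang}). Lemmas \ref{compact} and \ref{cont} now give a contradiction.
\end{proof}

\begin{lemma}[Invariance of the cone]\label{cone}
Let $\eta=\beta/(4J)$. There is $\delta_1\in(0,1)$ with the following property. Let $r\le\min(\delta_1,\sqrt T)$, and let $u$ and $v$ be $\delta_1$-close to $\phi\in\Sigma$ at $(z,r)$. Let $\phi'\in\Sigma$ satisfy $|\phi'-\phi|\le\delta_1$ for $|y|\le1/\delta_1$. Then every variation $w\in\cK(z,r,\phi)$ of $(u,v)$ satisfies
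\begin{enumerate}
\item $w\in\cK(z,r/e,\phi')$;
\item $\|\Pi_{\phi'}\cR_{r/e}w-S_\phi\Pi_\phi\cR_rw\|\le\eta\|\Pi_\phi\cR_rw\|$;
\item $\|\cR_{r/e}w-\cR_rw\|\ge\frac\beta4\|\cR_rw\|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $W=\cR_rw$, $W'=\cR_{r/e}w$ and $p=\|\Pi_\phi W\|$. Then $\|W\|\le2p$ and $[w]_r\le p$. If $\delta_1$ is small, Lemma \ref{step} gives $\|W'-S_\phi W\|\le\eta p/2$, and so $\|W'\|\le Cp$. Lemma \ref{cont} then gives $\|(\Pi_{\phi'}-\Pi_\phi)W'\|\le\eta p/2$. These two estimates prove (2).

We have $S_\phi\ge e^\beta$ on $\ran\Pi_\phi$, and $0\le S_\phi\le1$ on its orthogonal complement. Hence
\[
\|(1-\Pi_{\phi'})W'\|\le(1+\eta)p\le(e^\beta-\eta)p\le\|\Pi_{\phi'}W'\| .
\]
Also $[w]_{r/e}\le p$ by (\ref{sup}), which proves (1). Finally
\[
\|\Pi_\phi(W'-W)\|\ge(e^\beta-1-\eta)p\ge\beta p/2,
\]
which proves (3).
\end{proof}

\noindent\textbf{Choice of constants.} Profiles in $\Sigma$ are uniformly Lipschitz. So we can fix $\eps_1>0$ such that, for $\phi,\psi\in\Sigma$,
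\begin{equation}\label{eps1}
\|\phi-\psi\|\le2\eps_1\quad\Longrightarrow\quad|\phi-\psi|\le\delta_1/2\ \mbox{ for }|y|\le1/\delta_1 .
\end{equation}
The unit vectors of the spaces $\ran\Pi_\phi$, $\phi\in\Sigma$, form a compact set. Truncating and mollifying, we obtain numbers $R,C_0$ and a linear map $\iota$ from $H^k$ into the smooth functions supported in $\{|y|\le R\}$, such that
\begin{equation}\label{iota}
\|\iota f-f\|\le\|f\|/10,\qquad\sup|\iota f|\le C_0\|f\|
\end{equation}
for $f$ in any of these spaces. Now fix $\delta\le\min(\delta_1/4,1/R)$ so small that
\begin{itemize}
\item[(a)] $|P(p)-P(p')|\le1/20$ whenever $|p-p'|\le\delta$;
\item[(b)] if $r\le\delta^2$ and $u$ is $2\delta$-close to $\phi$ at $(z,r)$, then $\|\cR_\rho u-\phi\|\le\beta\eps_1/20$ for $r/e\le\rho\le r$.
\end{itemize}
Condition (b) can be met because $N$ is bounded.

Let $0<\rho_0\le\delta^2$. For $u_0\in C^\infty(M,N)$ let $\mathcal Z(u_0)$ be the set of centres $z=(x,T)$ such that
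\begin{itemize}
\item $\rho_0\le T\le1/\rho_0$, and $d(x_1,x_2)\ge\rho_0$ if $k=2$;
\item the solution $u$ is smooth on $[0,T)$ and satisfies (\ref{typeI});
\item for every $r\le\rho_0$, $u$ is $\delta$-close at $(z,r)$ to some element of $\Sigma$.
\end{itemize}

\begin{proposition}\label{nowhere}
The set $\mathcal B=\{u_0:\mathcal Z(u_0)\ne\emptyset\}$ is closed and has empty interior.
\end{proposition}

\begin{proof}
The graph of $\mathcal Z$ is closed. Indeed, (\ref{typeI}) passes to a limit of data and prevents the limit solution from blowing up before the limit of the times $T$. The last condition passes to the limit because $\Sigma$ is compact. The centres range over a compact set. Hence $\{u_0:\mathcal Z(u_0)\cap Q\neq\emptyset\}$ is closed for every closed set $Q$, and in particular $\mathcal B$ is closed.

Suppose that $\mathcal B$ has nonempty interior. We obtain a contradiction in four steps.

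\medskip
\noindent\textit{Step 1. A disc of data.} Let $Q$ run through a countable base of closed balls in the space of centres. By Baire's theorem there is $\bar u_0\in\mathcal B$ which lies on the boundary of none of the corresponding closed sets of data. Fix $\bar z=(\bar x,\bar T)\in\mathcal Z(\bar u_0)$. Then
\begin{equation}\label{lsc}
\mbox{each neighbourhood of $\bar z$ meets $\mathcal Z(u_0)$ for all $u_0$ close enough to $\bar u_0$.}
\end{equation}
From now on we use smooth frames near the points $\bar x_i$.

Fix $r_0<\rho_0/(2R)$ with $r_0\le\rho_0$ and $C_0r_0^q\le1/8$, and with $r_0R$ less than the injectivity radius. Put $r_j=e^{-j}r_0$. Let $\bar u$ be $\delta$-close to $\phi_0$ at $(\bar z,r_0)$, and identify $\ran\Pi_{\phi_0}$ isometrically with $\R^J$. For $a\in\R^J$ define a tangent section at time $\bar T-r_0^2/2$ by
\[
\zeta_a(\exp_{\bar x}(r_0y))=P(\bar u)\,(\iota a)(y),
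\]
extended by zero. By (\ref{iota}) and (a), $\|\cR_{r_0}\zeta_a-a\|\le|a|/5$ and $[\zeta_a]_{r_0}\le|a|/8$. By Lemma \ref{dense} there are solutions $\xi_a$ of the linearized flow along $\bar u$, linear in $a$, for which both quantities are at most $|a|/4$.

Let $u_\tau$ be the solution with initial map $\pi(\bar u_0+\xi_\tau(0))$. By continuity and (\ref{lsc}) there are a closed neighbourhood $\mathcal O$ of $\bar z$ and a closed ball $D\subset\R^J$ about $0$, of positive radius at most $\eps_1/4$, with the following properties. For all $\tau\in D$ the set $\mathcal Z(u_\tau(0))$ meets $\mathcal O$. For all $\tau\in D$ and $z\in\mathcal O$, the solution $u_\tau$ is $2\delta$-close to $\phi_0$ at $(z,r_0)$, and $w=a\cdot\nabla_\tau u_\tau$ satisfies
\begin{equation}\label{start}
\|\cR_{r_0}w-a\|\le|a|/3,\qquad[w]_{r_0}\le|a|/3 .
\end{equation}
By integration, (\ref{start}) also holds for $w=u_\tau-u_{\tau'}$ and $a=\tau-\tau'$. Thus all these variations belong to $\cK(z,r_0,\phi_0)$, and $\|\Pi_{\phi_0}\cR_{r_0}w\|\ge2|a|/3$.

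\medskip
\noindent\textit{Step 2. A covering.} Let $m\ge1$. Cover $\mathcal O$ by at most $Ce^{m(kn+2)}$ closed sets $Q\subset\mathcal O$, of diameter at most $\kappa r_m$ in $x$ and at most $\kappa r_m^2$ in $T$. The compact sets
\[
D_Q=\{\tau\in D:\ \mathcal Z(u_\tau(0))\cap Q\ne\emptyset\}
\]
cover $D$. Let $\tau\in D_Q$. By (\ref{higher}), moving the centre within $Q$ changes the rescalings of $u_\tau$ at scales $\rho\ge r_m/e$ by at most $C\kappa$. We fix $\kappa$ small, independently of $m$. Then for $\tau\in D_Q$, $z\in Q$ and $j\le m$,
\begin{equation}\label{recentre}
\mbox{$u_\tau$ is $2\delta$-close at $(z,r_j)$ to some element of $\Sigma$.}
\end{equation}

Fix a nonempty $D_Q$, a parameter $\tau_*\in D_Q$ and a centre $z\in Q$. For $1\le j\le m$ let $\phi_j$ be an element given by (\ref{recentre}) for $\tau_*$. Comparing at the scale $r_{j+1}$, we get $|\phi_{j+1}-\phi_j|\le4\delta\le\delta_1$ for $|y|\le1/\delta_1$ and $0\le j<m$.

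\medskip
\noindent\textit{Step 3. For every $\tau\in D_Q$ and $j<m$, the solution $u_\tau$ is $\delta_1$-close to $\phi_j$ at $(z,r_j)$.} Put $w=u_\tau-u_{\tau_*}$ and $W_j=\cR_{r_j}w$. We show by induction that
\[
w\in\cK(z,r_j,\phi_j)\qquad\mbox{ and }\qquad\|W_j\|\le\eps_1 .
\]
For $j=0$ this follows from (\ref{start}).

Assume it for some $j<m$, and let $u_\tau$ be $2\delta$-close to $\psi$ at $(z,r_j)$. By (b), $\|\psi-\phi_j\|\le2\eps_1$. By (\ref{eps1}), $u_\tau$ is then $\delta_1$-close to $\phi_j$, which is the assertion of this step. So Lemma \ref{cone} applies and gives $w\in\cK(z,r_{j+1},\phi_{j+1})$. By (b) again, $\|W_{j+1}-W_j\|\le\beta\eps_1/5$. Part (3) of Lemma \ref{cone} now gives $\|W_j\|\le4\eps_1/5$, and hence $\|W_{j+1}\|\le\eps_1$.

\medskip
\noindent\textit{Step 4. The measure of $D_Q$.} Consider the map
\[
G(\tau)=\Pi_{\phi_m}\cR_{r_m}u_\tau
\]
into the $J$-dimensional space $\ran\Pi_{\phi_m}$. It is smooth near $D_Q$, and $\|G\|$ is bounded in terms of $N$ alone.

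By Steps 1 and 3, Lemma \ref{cone} applies at all levels $j<m$ to $u_\tau-u_{\tau'}$ and to $a\cdot\nabla_\tau u_\tau$, for $\tau,\tau'\in D_Q$. By part (2) of that lemma, $\|\Pi_{\phi_j}\cR_{r_j}w\|$ does not decrease with $j$. Applied to the differences, this shows that $G$ is injective on $D_Q$.

Applied to the derivatives at $\tau\in D_Q$, it shows that the maps
\[
L_j:\R^J\to\ran\Pi_{\phi_j},\qquad L_ja=\Pi_{\phi_j}\cR_{r_j}(a\cdot\nabla_\tau u_\tau),
\]
are invertible. Moreover $L_{j+1}L_j^{-1}$ differs in norm by at most $\eta$ from the restriction of $S_{\phi_j}$ to $\ran\Pi_{\phi_j}$. Its singular values are therefore at least $(1-\eta)e^{|\mu|}$, where $\mu$ runs through the negative eigenvalues of $\phi_j$. By (\ref{sigma}),
\[
|\det L_{j+1}L_j^{-1}|\ge(1-\eta)^Je^{\sigma(\phi_j)}\ge e^{kn+2+\beta/2}.
\]
Now $DG=L_m$ and $|\det L_0|\ge(2/3)^J$. The area formula gives
\[
|D_Q|\le Ce^{-m(kn+2+\beta/2)} .
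\]
Summing over $Q$ we find $|D|\le Ce^{-m\beta/2}$ for every $m$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $A$, $1/\beta$ and $1/\rho_0$ run through the admissible positive integers, and let $k$ and $J_i$ run through the two situations above. Let $\mathcal G$ be the complement of the union of the corresponding sets $\mathcal B$. It is residual by Proposition \ref{nowhere}.

Suppose that a solution blows up with Type I and violates the conclusion. Then it has one blow-up point of constant index $J_1\ge n+2$, or two blow-up points of constant indices $J_1,J_2\ge n+1$. The sets $\omega(x_i)$ are compact and the eigenvalues are continuous. So $\omega(x_i)\subset\Sigma(A,J_i,\beta)$ for suitable $A$ and $\beta$. By Lemma \ref{mono}, for all small $r$ the solution is $\delta$-close at $((x,T),r)$ to some element of $\Sigma$. Hence $u_0\in\mathcal B$ for small $\rho_0$, and $u_0\notin\mathcal G$.
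\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
The last assertion is Lemma \ref{conical}. Let $\phi\in\omega(x)$ be conical, and let $V$ be given by (\ref{V}). Put
\[
g(s)=F(V)-F(\phi)+Ce^{-2s},\qquad\ell(s)=\|\cT(V)\|+e^{-s}.
\]
By (\ref{monoeq}) we have $g'\le-\ell^2/4$ and $\|\partial_sV\|\le C\ell$. Also $g\to0$, because $V(s_i)\to\phi$ along a sequence. So $g>0$.

As long as $\|V-\phi\|\le\eps$, Proposition \ref{loj} gives $g^{1-\theta}\le C\ell$, and therefore
\[
\|\partial_sV\|\le-C(g^\theta)' .
\]
Starting at $s_i$, we obtain $\|V(s)-\phi\|\le\|V(s_i)-\phi\|+Cg(s_i)^\theta$ until the left side reaches $\eps$. The right side tends to $0$ as $i\to\infty$. So for large $i$ the bound holds for all $s\ge s_i$, and $V(s)\to\phi$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{three} and \ref{spheres}]
A solution with $T<\infty$ has at least one blow-up point. If $n=3$, $N$ is analytic and (\ref{typeI}) holds, every blow-up point has a unique profile by Theorem \ref{unique}, and so has constant index. Theorem \ref{main} then gives Corollary \ref{three}. Corollary \ref{spheres} follows from these results and Lemma \ref{sphereindex}.
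\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{conical}]
A profile $\psi$ on $\R^2$ is constant. Indeed, differentiating $F(\psi(\lambda\,\cdot))$ at $\lambda=1$ gives $\int|y|^2|\nabla\psi|^2d\gamma=0$.

Let $\phi$ be a profile on $\R^3$. All its derivatives are bounded, by interior estimates for the solution $\phi(y/\sqrt{-2t})$. For $|a|=1$ the map $V(y,s)=\phi(y+e^sa)$ satisfies
\[
\partial_sV=\cT(V)=e^sa\cdot\nabla V .
\]
So $F(V)$ is nonincreasing and, as in Lemma \ref{mono}, the limits of $V$ as $s\to\infty$ are profiles. Since $\cT(V)$ is locally bounded, these limits are invariant in the direction $a$, and hence constant. Thus $F(V)\to0$, uniformly in $a$ by Dini's theorem. It follows that $h=|\nabla\phi|^2$ tends to zero at infinity.

The Bochner formula gives $(\cL+2)h\le Ch^2$. We use the maximum principle outside a large ball. It is valid for bounded functions, because $(\cL+c)|y|^2>0$ there for $c>0$. Note that
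\[
(\cL+c)|y|^{-\alpha}=(c-\alpha)|y|^{-\alpha}+O(|y|^{-\alpha-2}).
\]
First $(\cL+1)h\le0$ for large $|y|$, so $h\le C|y|^{-3/4}$. Then $(\cL+2)h\le C|y|^{-3/2}$, so $h\le C|y|^{-3/2}$. Finally $(\cL+2)h\le C|y|^{-3}$, and comparison with a multiple of $|y|^{-2}-|y|^{-3}$ gives $h\le C|y|^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{loj}]
Write $P=P(\phi)$, $P^\perp=1-P$ and $\cJ=\cJ_\phi$. Consider the Banach spaces
\[
Y=\{f:\jb y^{3/2}f\in L^\infty\},\qquad X=\{w\in C^1:\ w,\ \jb y\nabla w\in L^\infty,\ \cL w\in Y\}.
\]
By the product and chain rules, multiplication is continuous on $X$, and composition with a function analytic near the closure of the range is an analytic map on $X$. Since $\phi$ is conical, $\cL\phi$ and $\cL P$ are $O(\jb y^{-2})$. In particular $\phi,P\in X$.

\medskip
\noindent\textit{Step 1. $\cJ:PX\to PY$ is Fredholm of index zero.} Let $\|f\|_Y\le1$ and $\lambda=e^{-t}$. Mehler's formula
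\[
e^{-t\cL}f(y)=\int f\big(\lambda y+\sqrt{1-\lambda^2}\,y'\big)\,d\gamma(y')
\]
gives
\[
|e^{-t\cL}f|\le C\jb{\lambda y}^{-3/2},\qquad|\nabla e^{-t\cL}f|\le\frac{C\lambda}{\sqrt{1-\lambda^2}}\jb{\lambda y}^{-3/2}.
\]
If $\int f\,d\gamma=0$, the second bound also gives $|e^{-t\cL}f|\le C\lambda\jb y$ for $t\ge1$. Integrating these bounds, we see that $w=\int_0^\infty e^{-t\cL}f\,dt$ lies in $X$ and solves $\cL w=f$. So the range of $\cL:X\to Y$ consists of the functions of mean zero. The kernel consists of the constants, and the index is zero.

The operator $\cJ P+P^\perp\cL P^\perp$ differs from $\cL$ by an operator of the form $O(\jb y^{-1})\nabla+O(\jb y^{-2})$. Such an operator is compact from $X$ to $Y$, by local $W^{2,p}$ estimates and because $2>3/2$. So the indices of the two diagonal blocks add up to zero. Each block is symmetric with respect to $\gamma$, so its kernel annihilates its range and its index is at most zero. Both indices therefore vanish.

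\medskip
\noindent\textit{Step 2. A finite-dimensional family.} Let $e_1,\dots,e_p$ be a basis of the kernel of $\cJ$ in $H$. Choose smooth compactly supported tangent fields $\kappa_i$ with $\ip{\kappa_i}{e_j}=\delta_{ij}$. For $\xi\in PX$, $b\in\R^p$ and $U=\pi(\phi+\xi)$, consider the analytic map
\[
(\xi,b)\mapsto\Big(P\big(\cT(U)-P(U)\,b\cdot\kappa\big),\ \big(\ip{U-\phi}{\kappa_i}\big)_i\Big)\in PY\times\R^p .
\]
Here $\cT(U)=-P(U)\cL U$. The derivative at zero is
\[
(\xi,b)\mapsto\big(-\cJ\xi-b\cdot\kappa,\ (\ip\xi{\kappa_i})_i\big).
\]
It is injective, even for tangent $\xi\in H^1$: pairing with the $e_j$ gives $b=0$, and then $\xi=0$. By Step 1 it is invertible.

For small $\xi$ the projection $P$ is injective on $T_UN$. The analytic inverse function theorem therefore gives maps $\phi_a\in X$ with values in $N$ and vectors $b(a)$, analytic in $a\in\R^p$ near $0$, such that $\phi_0=\phi$ and
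\[
\cT(\phi_a)=P(\phi_a)\,b(a)\cdot\kappa,\qquad\ip{\phi_a-\phi}{\kappa_i}=a_i .
\]
The function $a\mapsto F(\phi_a)$ is analytic, with gradient $-b(a)$. By the {\L}ojasiewicz gradient inequality, for some $\theta\in(0,\frac12]$ and all small $a$,
\begin{equation}\label{finite}
|F(\phi_a)-F(\phi)|^{1-\theta}\le C|b(a)| .
\end{equation}

\medskip
\noindent\textit{Step 3. Comparison with the family.} Given $V$, put $a_i=\ip{V-\phi}{\kappa_i}$ and $w=V-\phi_a$, so that $\ip w{\kappa_i}=0$. We claim that, if $\eps$ is small,
\begin{equation}\label{claim}
\|w\|_{H^1}+|b(a)|\le C\|\cT(V)\| .
\end{equation}
As in (\ref{var}), we have
\[
-\cL w+B_V\nabla w+C_Vw=\cT(V)-P(\phi_a)\,b\cdot\kappa
\]
with uniformly bounded coefficients. Hence
\begin{equation}\label{apriori}
\|w\|_{H^1}\le C\big(\|w\|+|b|+\|\cT(V)\|\big).
\end{equation}

If (\ref{claim}) fails, there is a sequence $V\to\phi$ in $H$ with $\|\cT(V)\|=o(\|w\|_{H^1}+|b|)$. By the $C^2$ bound it converges in $C^1_{loc}$, so $B_V,C_V\to B_\phi,C_\phi$ locally uniformly. Divide $(w,b)$ by $\|w\|_{H^1}+|b|$ and pass to a limit $(\xi,\bar b)$, weakly in $H^1$ and strongly in $H$. The limit is nonzero by (\ref{apriori}). The field $\xi$ is tangent as in (\ref{tang}), and it satisfies $\cJ\xi=\bar b\cdot\kappa$ and $\ip\xi{\kappa_i}=0$. This contradicts the injectivity in Step 2, and proves (\ref{claim}).

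Finally,
\[
F(V)-F(\phi_a)=\tfrac12\|\nabla w\|^2+\ip{\Gamma(\phi_a)(\nabla\phi_a,\nabla\phi_a)}{w}-\ip{\cT(\phi_a)}{w}.
\]
The vector $\Gamma(\phi_a)(\nabla\phi_a,\nabla\phi_a)$ is bounded and normal to $N$ at $\phi_a$, and the normal part of $w$ is $O(|w|^2)$. So (\ref{claim}) gives $|F(V)-F(\phi_a)|\le C\|\cT(V)\|^2$. Together with (\ref{finite}) and (\ref{claim}), this proves the inequality when $\|\cT(V)\|\le1$. In the other case it holds because $F(V)$ is bounded.
\end{proof}

\end{document}
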